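\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dist}{\textnormal{\textsf{dist}}}
\newcommand{\dep}{\textnormal{\textsf{dep}}}
\newcommand{\rt}{\textnormal{\textsf{root}}}
\newcommand{\pr}{\textnormal{\textsf{pr}}}
\newcommand{\aset}{\mathcal{A}}

\begin{document}

\begin{titlepage}
\title{A $\mathrm{poly}(\log r)$ Upper Bound for Steiner Point Removal\\ in $K_r$-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
The Steiner point removal (SPR) problem asks to replace a weighted graph by a weighted minor on a prescribed set of terminals, while changing the distances between terminals by as small a factor as possible. This factor is the \emph{stretch} of the minor.

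For $K_r$-minor-free graphs, the best published upper bound on the stretch is $2^{O(r\log r)}$ [Chang-Conroy-Le-Milenkovi\'c-Solomon-Than, 2024], while the known hard instances force only $\Omega(\sqrt{\log r})$ [Chen-Tan, 2024; Chandrasekaran-Chekuri-Chen-Zhu, 2026]. We prove an upper bound of $(\log r)^{O(1)}$ for any number of terminals, so the optimal stretch is $(\log r)^{\Theta(1)}$. The same holds for graphs of treewidth $r$ and for graphs of genus $r$.
\end{abstract}
\end{titlepage}

\section{Introduction}

An instance of the Steiner point removal (SPR) problem consists of an undirected graph $G$ with edge lengths and a set $T\subseteq V(G)$ of \emph{terminals}. A solution is an edge-weighted minor $H$ of $G$ on the vertex set $T$. It has \emph{stretch} $\alpha$ if
\[\dist_G(t,t')\le \dist_H(t,t')\le \alpha\cdot\dist_G(t,t')\qquad\text{for all }t,t'\in T.\]

The problem goes back to Gupta \cite{Gup01}, who obtained stretch $8$ on trees, and this constant is optimal \cite{CXKR06}. On general graphs, Kamma, Krauthgamer and Nguyen \cite{KKN15} gave the first bound polylogarithmic in $|T|$, and the work of Cheung \cite{Che18} and Filtser \cite{Fil18} brought it down to $O(\log|T|)$. Chen and Tan \cite{CT24} showed that a power of $\log |T|$ is necessary by proving a lower bound of $\Omega(\sqrt{\log|T|/\log\log|T|})$. Chandrasekaran, Chekuri, Chen and Zhu \cite{CCCZ26} sharpened it to $\Omega(\sqrt{\log|T|})$.

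A second line of research seeks bounds that depend on the structure of $G$ and not on $|T|$. Constant stretch was obtained for outerplanar graphs \cite{BG08} and, through Filtser's scattering partitions \cite{Fil20}, for series-parallel graphs \cite{HL22}. Chang, Conroy, Le, Milenkovi\'c, Solomon and Than \cite{CCL24} then proved that $K_r$-minor-free graphs admit stretch $2^{O(r\log r)}$. If $H$ may be random and each distance need only be preserved in expectation, a bound polylogarithmic in $r$ follows from padded decompositions \cite{EGK14,FFI24,CF25}.

For a single minor, a doubly exponential gap remained. The hard instances of \cite{CT24,CCCZ26} have $2|T|$ vertices, and as a function of $r$ they give a lower bound of only about $\sqrt{\log r}$. The same gap appears for graphs of treewidth $r$ (see \cite{FFI24}). We show that the lower bound is correct up to a polynomial.

\begin{theorem}\label{thm:main}
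There is an absolute constant $C$ such that for every $r\ge 3$, every edge-weighted $K_r$-minor-free graph $G$ and every $T\subseteq V(G)$, the instance $(G,T)$ has an SPR solution with stretch $O(\log^C r)$. It is enough to assume that $G-T$ is $K_r$-minor-free.
\end{theorem}

Together with \cite{CT24}, this shows that the optimal stretch for $K_r$-minor-free graphs is $(\log r)^{\Theta(1)}$. The same is true for treewidth $r$ and for Euler genus $r$, since such graphs exclude $K_{O(r)}$ and the instances of \cite{CT24} have $O(|T|)$ edges. Every instance has a minor on $O(|T|^4)$ vertices that preserves terminal distances exactly \cite{KNZ14}. Hence Theorem~\ref{thm:main} contains, up to the value of the exponent, the main results of both lines of research. Our constant $C$ is large, and we leave the optimal exponent open.

\paragraph{Techniques.}
Following \cite{Fil20,CCL24}, we partition the graph into connected clusters of small diameter so that nearby vertices are few clusters apart. Our main step shows that such partitions survive arbitrarily many clique-sums of order $w$, with a loss polylogarithmic in $w$. Random clustering does not directly give this, because one random choice can affect unboundedly many branches of the decomposition. We instead go down the decomposition deterministically, using two ideas.

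First, as in the greedy spanner \cite{ADD93}, we reserve a path between two clustered vertices whenever they are near each other in the unclustered graph but far apart in the clustered one. Reserved paths create new such pairs. A doubling argument shows that this cascade gets only $O(\log w)$ paths away from each separator.

Second, a short path may be consumed a little at a time by a long succession of clusters. We let each cluster take only a truncated Voronoi cell, which ensures that the truncation radius can never rise by much along such a succession. We then choose bounded, slowly varying radii that are forced to rise along every succession that has no shortcut. This choice borrows from the deterministic coin tossing of Cole and Vishkin \cite{CV86}.

The pieces of the decomposition are handled with the planar case of \cite{CCL24} and the polynomial bounds of Gorsky, Seweryn and Wiederrecht \cite{GSW25} for the graph minor structure theorem.

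\section{Preliminaries}

Logarithms are binary, graphs are finite, and edge lengths are positive. Among parallel edges we keep only a shortest one. The \emph{diameter} of a vertex set is always measured in the subgraph that it induces.

\subsubsection*{Shortcut partitions.}

We use a one-parameter variant of the shortcut partitions of \cite{CCL24}. Given a partition of the vertices of a weighted graph into \emph{clusters}, an edge is \emph{crossing} if its ends lie in different clusters. For an integer $h\ge1$, the partition is an \emph{$h$-shortcut partition} if
\begin{itemize}
\item every cluster has diameter at most $h$; and
\item any two vertices at distance at most $1$ are joined by a walk of length at most $h$ with at most $h$ crossing edges.
\end{itemize}
A graph is \emph{$h$-good} if it has an $h$-shortcut partition for \emph{every} choice of edge lengths.

\begin{observation}\label{obs:basic}
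\textnormal{(a)} Subgraphs and disjoint unions of $h$-good graphs are $h$-good.

\textnormal{(b)} In an $h$-shortcut partition, two vertices at distance at most $s$ are joined by a walk whose length and number of crossing edges are both at most $2h(s+1)$.

\textnormal{(c)} If all clusters have diameter at most $h$, and any two vertices at distance at most $1$ are joined by a walk with at most $h$ crossing edges, each of length at most $1$, then the partition is a $3h^2$-shortcut partition.
\end{observation}
\begin{proof}
For subgraphs, give every missing edge length $h+1$. Disjoint unions are immediate. For (b), split a shortest path greedily into at most $s+1$ subpaths of length at most $1$, separated by at most $s$ single edges. For (c), replace each part of the walk inside a cluster by a shortest path in that cluster.
\end{proof}

Chang et al.\ \cite[Theorem 1.2]{CCL24} show that for every $\Delta>0$, a weighted planar graph has a partition into clusters of diameter at most $\Delta$ such that any two vertices at distance at most $\Delta$ are joined by a walk with $O(1)$ crossing edges. Deleting the edges longer than $1$ and taking $\Delta=1$ gives the following.

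\begin{theorem}[\cite{CCL24}]\label{thm:planar}
Planar graphs are $O(1)$-good.
\end{theorem}

\subsubsection*{Tree decompositions and near-embeddings.}

Consider a rooted tree decomposition of $G$ with bags $V_x$. We write $S_x$ for the intersection of $V_x$ with the bag of the parent of $x$, with $S_x=\emptyset$ at the root. We write $U_x$ for the union of the bags in the subtree of $x$, minus $S_x$. Every edge that leaves $U_x$ ends in $S_x$. The set $U_x\setminus V_x$ is the disjoint union of the sets $U_y$ over the children $y$ of $x$. The \emph{adhesion} is $\max_x|S_x|$. The \emph{torso} of $x$ is obtained from $G[V_x]$ by turning $S_x$, and $S_y$ for every child $y$, into cliques.

A graph $G$ is \emph{$q$-near-embeddable} if there is a set $A$ of at most $q$ vertices such that $G-A=G_0\cup G_1\cup\dots\cup G_k$, where $k\le q$ and:
\begin{itemize}
\item $G_0$ is drawn in a surface of Euler genus at most $q$, and the \emph{vortices} $G_1,\dots,G_k$ are pairwise vertex-disjoint;
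\item each vortex $G_i$ has a disc in the surface, and the interiors of these discs are disjoint from each other and from the drawing;
\item the vertices $v_1,\dots,v_s$ shared by $G_i$ and $G_0$ lie in this order on the boundary of the disc of $G_i$, and $G_i$ has a path decomposition $(P_1,\dots,P_s)$ of width at most $q$ with $v_j\in P_j$ for all $j$.
\end{itemize}
We use the structure theorem of Robertson and Seymour \cite{RS03} with polynomial bounds.

\begin{theorem}[{\cite[Theorem 1.1]{GSW25}}]\label{thm:structure}
For some $q=r^{O(1)}$, every $K_r$-minor-free graph has a tree decomposition of adhesion at most $q$ in which every torso is a subgraph of a $q$-near-embeddable graph.
\end{theorem}

The cited statement is phrased with clique-sums, and with surfaces in which $K_r$ does not embed. These surfaces have Euler genus $O(r^2)$. The adhesion is polynomial because cliques in a $q$-near-embeddable graph have size $q^{O(1)}$ \cite{JW13}.

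\section{Proof of Theorem~\ref{thm:main}}

We derive Theorem~\ref{thm:main} from the following statement, which does not mention terminals.

\begin{lemma}\label{lem:main}
Every $K_r$-minor-free graph is $(\log r)^{O(1)}$-good.
\end{lemma}

Suppose that $T$ meets every component of $G$. A \emph{$T$-forest} is a spanning forest of $G$ in which every tree contains exactly one vertex of $T$, its root. Let $\rt(v)$ be the root of the tree of $v$, and let $\dep(v)$ be the length of the tree path from $v$ to $\rt(v)$. The \emph{minor of the forest} is the graph $H$ obtained by contracting the trees, where an edge $(u,v)$ of length $\ell$ between two trees gets length $\dep(u)+\ell+\dep(v)$. Each edge of $H$ thus corresponds to a path of the same length in $G$, so $\dist_H\ge\dist_G$ on $T$.

Components without terminals can be deleted, so Lemma~\ref{lem:main} and the next lemma imply Theorem~\ref{thm:main}. The next lemma is the reduction of \cite{Fil20,CCL24}. We include a proof because we will also need the bound on depths.

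\begin{lemma}\label{lem:forest}
Let $G$ be a weighted graph, let $T$ meet every component of $G$, and let $G-T$ be $h$-good. Then for some $\alpha=O(h^{12})$ there is a $T$-forest with minor $H$ such that $\dep(v)\le\alpha\cdot\dist_G(v,T)$ for all $v$, and $\dist_H(t,t')\le\alpha\cdot\dist_G(t,t')$ for all $t,t'\in T$.
\end{lemma}
\begin{proof}
Scale so that all edges have length at least $1$. Put $\zeta=100h^3$ and $\Delta_i=\zeta^i$. We grow the forest in rounds. Let $A_i$ be its vertex set after round $i$, with $A_0=T$.

In round $i\ge1$, take an $h$-shortcut partition of $G-A_{i-1}$ with all lengths divided by $\Delta_i$. Call an edge \emph{short} if its length is at most $h\Delta_i$. A cluster has level $0$ if it has a short edge to $A_{i-1}$. The other levels are given by breadth-first search over short edges between clusters. We attach all clusters of level at most $2h$, in order of level. A cluster is attached by a short edge to the previous level (or to $A_{i-1}$), together with a shortest-path tree of the cluster from the end of that edge. The maximum depth grows by at most $(2h+1)\cdot 2h\Delta_i\le 6h^2\Delta_i$, so by induction
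\begin{equation}\label{eq:depth}
\dep(v)\le 7h^2\Delta_i\qquad\text{for all }v\in A_i.
\end{equation}
If $v\notin A_{i-1}$ and $\dist_G(v,T)\le\Delta_i$, then a shortest path from $v$ to $T$ reaches a cluster of level $0$ before it enters $A_{i-1}$. So the cluster of $v$ has level at most $h$, and $v\in A_i$. With \eqref{eq:depth}, this gives $\dep(v)\le 7h^2\zeta\cdot\dist_G(v,T)$ for every $v$.

Let $u\notin T$, let $\rho=\dist_G(u,T)$, and let $\dist_G(u,v)\le\rho/2$. We claim that
\begin{equation}\label{eq:local}
\dist_H(\rt(u),\rt(v))=O(h^{12})\cdot\rho.
\end{equation}
Take the least $i\ge1$ with $14h^2\Delta_i\ge\rho$, so that $\Delta_{i-1}\le\rho$. A shortest $u$-$v$ path stays at distance at least $\rho/2$ from $T$, so it avoids $A_{i-1}$ by \eqref{eq:depth}. Observation~\ref{obs:basic}(b) gives a $u$-$v$ walk in $G-A_{i-1}$ of length at most $16h^3\Delta_i$ with at most $16h^3$ crossing edges of round $i$. All its vertices are within distance $30h^3\Delta_i\le\Delta_{i+1}$ of $T$.

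Consider a maximal part of this walk inside one cluster. If the cluster is attached in round $i$, the part lies in one tree. Otherwise it avoids $A_i$ and has length at most $\Delta_{i+1}$, and we replace it by the walk that the partition of round $i+1$ provides. That walk starts at level at most $h$, so it visits only clusters of level at most $2h$, each of which lies in one tree. The resulting $u$-$v$ walk lies in $A_{i+1}$ and changes trees $O(h^4)$ times. Each change gives an edge of $H$ of length at most $15h^2\Delta_{i+1}\le15h^2\zeta^2\rho$. This proves \eqref{eq:local}.

Finally, cut a shortest path between two terminals into pieces. A piece starts at a vertex $u$, continues to the last vertex $v$ within distance $\dist_G(u,T)/2$ of $u$, and then takes one more edge. (If $u\in T$ then $v=u$.) A piece of length $s$ lies within distance $3s$ of $T$. By \eqref{eq:local} and the bound on depths, the roots of its ends are at distance $O(h^{12})\cdot s$ in $H$. We sum over the pieces.
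\end{proof}

The rest of the paper proves Lemma~\ref{lem:main}. We begin with two tools.

For a weighted graph $G$ and $S\subseteq V(G)$, an \emph{$S$-minor} is a weighted graph on $S$ obtained by contracting disjoint connected sets, each containing exactly one vertex of $S$, and deleting all other vertices. We require that every edge $(s,s')$ has length at least $\dist_G(s,s')$, and that no edge of $G[S]$ becomes longer.

\begin{lemma}\label{lem:elim}
Let $G$ be a weighted graph and let $S\subseteq V(G)$. If $G-S$ is $h$-good and every $S$-minor of $G$ has an $h$-shortcut partition, then $G$ has an $h^{O(1)}$-shortcut partition.
\end{lemma}
\begin{proof}
Start with $T=S$, and while some vertex is at distance at least $1$ from $T$, add it to $T$. Apply Lemma~\ref{lem:forest}. All depths are at most $\alpha$, and $H[S]$ is an $S$-minor. Take an $h$-shortcut partition of $H[S]$, add the vertices of $T\setminus S$ as singletons, and replace every root by its tree. The resulting clusters of $G$ have diameter at most $h+2\alpha$.

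If $\dist_G(u,v)\le1$, then $\rt(u)$ and $\rt(v)$ are joined in $H$ by a path of length at most $D=\alpha(2\alpha+1)$. Edges of $H$ that meet $T\setminus S$ have length at least $1$, so the path has at most $D$ of them. We apply Observation~\ref{obs:basic}(b) to each of the at most $D+1$ subpaths in $H[S]$ between these edges, and expand the edges of $H$ into paths of $G$. This gives a $u$-$v$ walk whose length and number of crossing edges are $O(hD^2)$.
\end{proof}

The second tool combines the exponential shifts of Miller, Peng and Xu \cite{MPX13} with the Lov\'asz Local Lemma, as is done for doubling graphs in \cite{Fil20}.

\begin{lemma}\label{lem:shift}
Let $G$ be a weighted graph, let $X\subseteq V(G)$, and let $n\ge2$. Suppose that every vertex is within distance $1$ of $X$, and that every ball of radius $R\ge1$ contains at most $nR$ vertices of $X$. Then $G$ has an $O(\log^2n)$-shortcut partition.
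\end{lemma}
\begin{proof}
Let $m=\lceil c\log n\rceil$ for a large constant $c$. For $x\in X$, draw independent exponential variables $e_x$ with $\Pr[e_x>4]=1/2$, and put $\delta_x=\min\{e_x,4m\}$. Assign each vertex $v$ to the $x\in X$ that maximizes $\delta_x-\dist_G(v,x)$, breaking ties by a fixed order. Then $\dist_G(v,x)\le4m+1$, and every vertex on a shortest $v$-$x$ path is also assigned to $x$. So clusters have diameter at most $8m+2$.

For $z\in X$, let $X_z$ be the set of vertices of $X$ within distance $4m+3$ of $z$. If the cluster of $x$ meets the ball of radius $2$ around $z$, then $x\in X_z$ and $\delta_x-\dist_G(z,x)$ is within $4$ of its maximum. Call $z$ \emph{bad} if $e_x>4m$ for some $x\in X_z$, or if the largest and the $(m+1)$st largest of the values $e_x-\dist_G(z,x)$, $x\in X_z$, differ by at most $4$. Condition on the $(m+1)$st value and on which $m$ values exceed it. By memorylessness, each of these independently exceeds it by more than $4$ with probability at least $1/2$. Hence $z$ is bad with probability at most $(n(4m+3)+1)2^{-m}$. This event is independent of all but $n(8m+6)$ of the other such events. By the Local Lemma, there is an outcome in which no $z$ is bad. Then every path of length at most $1$ meets at most $m$ clusters, and Observation~\ref{obs:basic}(c) applies.
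\end{proof}

\begin{corollary}\label{cor:base}
Let $n\ge2$. A graph is $(\log 2n)^{O(1)}$-good if \textnormal{(a)} it has at most $n$ vertices of degree at least $3$, or \textnormal{(b)} it has Euler genus at most $n$.
\end{corollary}
\begin{proof}
Fix edge lengths. In both cases we find a set $S$ such that $G-S$ is planar and Lemma~\ref{lem:shift} applies to every $S$-minor. Theorem~\ref{thm:planar} and Lemma~\ref{lem:elim} then finish the proof. For (a), let $S=X$ be the set of vertices of degree at least $3$.

For (b), assume that $G$ is connected, and take a shortest-path tree rooted at a vertex $o$. By the tree-cotree decomposition \cite{Epp03,DMW17}, there are at most $2n$ tree paths starting at $o$ whose deletion leaves a planar graph. Let $S$ be the set of their vertices. On each path and for each integer $j$, put into $X$ the first vertex whose distance from $o$ lies in $[j,j+1)$, if there is one. In an $S$-minor these paths keep their lengths, so every vertex is within distance $1$ of $X$. The function $\dist_G(o,\cdot)$ is $1$-Lipschitz on the $S$-minor, so a ball of radius $R\ge 1$ contains at most $2n(2R+2)\le 8nR$ vertices of $X$.
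\end{proof}

The central step is the following lemma, which we prove in Section~\ref{sec:sum}.

\begin{lemma}\label{lem:sum}
Let $w,h\ge2$. If $G$ has a tree decomposition of adhesion at most $w$ whose torsos are $h$-good, then $G$ is $(h\log w)^{O(1)}$-good.
\end{lemma}

By Corollary~\ref{cor:base}(a), it implies that graphs of treewidth at most $w$ are $(\log 2w)^{O(1)}$-good.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By Theorem~\ref{thm:structure} and Lemma~\ref{lem:sum}, it suffices to show that a $q$-near-embeddable graph $G$ is $(\log q)^{O(1)}$-good. An $A$-minor has at most $q$ vertices. So by Lemma~\ref{lem:elim} and Corollary~\ref{cor:base}(a), it suffices to treat $G-A$. We apply Lemma~\ref{lem:elim} to $G-A$, with $S$ the set of all vertices of the vortices. The graph $G-A-S$ is a subgraph of $G_0$, so Corollary~\ref{cor:base}(b) applies to it. It remains to show that every $S$-minor $H$ of $G-A$ has treewidth $q^{O(1)}$.

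Every edge with an end outside $S$ belongs to $G_0$. Hence $H=H_0\cup G_1\cup\dots\cup G_k$, where $H_0$ is the corresponding minor of $G_0$ on $S\cap V(G_0)$. For each vortex, add to $H_0$ the path $(v_1,\dots,v_s)$ and a new vertex adjacent to $v_1,\dots,v_s$. The resulting graph has Euler genus at most $q$, since these additions can be drawn in the discs before contracting. It is dominated by at most $q$ vertices, so each of its components has radius at most $3q$. A graph of Euler genus $g$ and radius $d$ has treewidth at most $(2g+3)d$ \cite{DMW17}, so our graph has a tree decomposition of width $O(q^2)$. In every bag, delete the new vertices and replace each $v_j$ by $P_j$. A vortex vertex belongs to $P_j$ for an interval of indices $j$, and the corresponding vertices $v_j$ form a path. So the bags that contain it form a subtree. We obtain a tree decomposition of $H$ of width $O(q^3)$.
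\end{proof}

\section{Proof of Lemma~\ref{lem:sum}}\label{sec:sum}

Fix edge lengths. We may delete all edges longer than $1$. Ties between paths of equal length are broken by a fixed infinitesimal perturbation, so that two shortest paths in the same graph are disjoint or intersect in a subpath. We set
\[W=w+w^2,\qquad L=4N,\qquad M=6(L+1)W,\qquad Q=M(W+1),\]
where $N$ is the least positive integer for which $N-1\ge32\log Q$. We also set
\[\Lambda=6L+10,\qquad Z=(\lfloor\log w\rfloor+1)(\Lambda+4).\]
Thus $N,L,\Lambda=O(\log w)$ and $Z=O(\log^2w)$.

\subsection{The construction}

Initially all vertices are \emph{free} and all edges are unmarked. We will \emph{claim} vertices and \emph{mark} edges. At any moment, $d^*$ denotes distance in the subgraph induced by the claimed vertices, where marked edges keep their lengths and unmarked edges have length $1$. This distance never increases. Some claimed vertices are \emph{centers}. The claimed vertices are partitioned into trees of marked edges, each containing one center, its root. The tree of a center $z$ has depth at most a \emph{radius} $b(z)\in[0,2]$. The radii are chosen in Section~\ref{sec:radii}, and nothing before that depends on the choice.

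A \emph{route} of a free vertex $u$ is a walk that starts at $u$, passes through free vertices until it reaches a claimed vertex, and then follows the tree of that vertex to its center. Let $f(u)$ be the length of a shortest route of $u$, or $\infty$ if there is none.

We perform one \emph{step} for each node $x$ of the decomposition, parents before children. When step $x$ starts, all of $S_x$ is claimed. Let $F_x$ be the set of vertices of $U_x$ that are free at this moment. For a child $y$ of $x$, a \emph{$y$-path} is a path of length at most $\Lambda$ whose inner vertices lie in $F_x\cap U_y$. The set $F_x$ is fixed during the step, so a $y$-path may pass through vertices claimed earlier in the same step. The step has three phases.

\begin{enumerate}
\item Claim the vertices of $F_x\cap V_x$ and mark all edges between them. For every child $y$ and every two vertices of $F_x\cap S_y$ that are joined by a $y$-path, take the shortest such path, claim its vertices, and mark its edges. These paths are \emph{bridges}.

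\item While there are a child $y$ and claimed vertices $p,p'$ with $d^*(p,p')>5Z$ that are joined by a $y$-path, take the shortest $y$-path between them. Claim its inner vertices, and mark all its edges except the first and the last. These paths are \emph{links}. Afterwards $d^*(p,p')\le\Lambda+2$, so the phase ends.

The vertices claimed in Phases 1 and 2 are the centers of step $x$. They form a graph $B_x$ with the edges marked in these two phases.

\item For $u\in F_x$, let $g(u)$ be the distance from $u$ to $V(B_x)$ in $G[F_x]$. Fix a shortest-path forest rooted at $V(B_x)$, and let $z(u)$ be the root of $u$ if $g(u)<\infty$. With $f$ evaluated at the start of the step, claim every such $u$ that satisfies
\[g(u)\le f(u)\qquad\text{and}\qquad g(u)\le b(z(u)).\]
Add its forest path to the tree of $z(u)$, and mark the edges of that path.
\end{enumerate}

The function $f$ is $1$-Lipschitz on $G[F_x]$, and $g$ decreases at unit rate along forest paths. So if $u$ satisfies the two conditions, then its whole forest path does, and Phase 3 is well defined. Step $x$ claims only vertices of $U_x$, and in the end every vertex is claimed.

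\begin{observation}\label{obs:route}
Let $u\in F_x$ have $f(u)<\infty$ at the start of step $x$, and suppose that $u$ stays free. If $g(u)\le f(u)$, then after the step the forest path from $u$ to $z(u)$ is a shortest route of $u$. Otherwise, every shortest route of $u$ before the step is a shortest route after it.
\end{observation}
\begin{proof}
A route after the step either was a route before it, or is a walk in $G[F_x]$ to $V(B_x)$. So its length is at least $\min\{f(u),g(u)\}$. The forest path is a route of length $g(u)$, which proves the first statement. Now let $g(u)>f(u)$, and let $v$ be a vertex of $F_x$ on the free part of an old shortest route, at distance $s$ from $u$ along the route. Then $f(v)\le f(u)-s<g(u)-s\le g(v)$, so $v$ stays free.
\end{proof}

A \emph{branch} is a path $x_0,x_1,\dots$ in the decomposition tree that starts at the root. With respect to a branch, a vertex $v$ has \emph{time} $\tau(v)=t$ if it is claimed in step $x_t$, and $\tau(v)=\infty$ if it is claimed in no step of the branch. Before step $x_t$, only the steps $x_0,\dots,x_{t-1}$ claim vertices of $U_{x_t}\cup S_{x_t}$. In particular, all vertices of $S_{x_t}$ have time less than $t$. Therefore:
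\begin{equation}\label{eq:stay}
\text{a walk from a vertex of time $t$ stays in $F_{x_t}$ until it meets a vertex of time less than $t$.}
\end{equation}

\begin{observation}\label{obs:closed}
Let $\tau(p')\le\tau(p)=t<\infty$. If $p$ and $p'$ are joined by a walk of length at most $\Lambda-4$ whose inner vertices have time at least $t$, then $d^*(p,p')\le11Z$ after step $x_t$.
\end{observation}
\begin{proof}
Let $x=x_t$. Extend each end of time $t$ along its tree to its center, and shorten the walk to a path. By \eqref{eq:stay}, this path has length at most $\Lambda$ and its inner vertices lie in $F_x$. Both of its ends are claimed by the end of Phase 2. Split the path at its inner vertices that lie in $V_x$. Each piece is an edge or a $y$-path for some child $y$. By Phase 2, the ends of the first piece are at $d^*$-distance at most $5Z$, and so are the ends of the last piece. Every other piece has both ends in $F_x\cap V_x$, so it is a marked edge or can be replaced by a bridge that is no longer. Hence $d^*(p,p')\le10Z+\Lambda+4\le11Z$.
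\end{proof}

\subsection{Bounding the number of links}

\begin{lemma}\label{lem:anchor}
Let $y$ be a node, and let $v\in U_y\cup S_y$ be claimed before step $y$. Then there is a claimed vertex $s\in S_y$ with $d^*(v,s)\le Z$ from the moment at which $v$ is claimed.
\end{lemma}

Here each bridge, each link, and each Phase 3 is processed in a single moment. We fix one such $s$ and call it the \emph{anchor} of $v$.

\begin{proof}
A vertex of $S_y$ is its own anchor. Let $v\in U_y$ be a first counterexample, and consider the moment at which it is claimed.

Let $u\in U_y$ be any claimed vertex with $d^*(u,S_y)>\Lambda+4$ at this moment. The center of its tree lies in $U_y$, and so lies in no bag of a proper ancestor of $y$. That center was not claimed by a bridge, because the ends of a bridge lie outside $U_y$. So it was claimed by a link. Call the two ends of this link the \emph{sources} of $u$. They were claimed before $u$. They have been within $d^*$-distance $\Lambda+4$ of $u$ since $u$ was claimed. Just before the link was added, their $d^*$-distance from each other exceeded $5Z$.

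Let $d=\lfloor\log w\rfloor+1$. Since $d^*(v,S_y)>d(\Lambda+4)$, we can start at $v$ and take sources $d$ times, without leaving $U_y$. This gives a complete binary tree of depth $d$ labeled by vertices. The labels of its leaves were claimed before $v$, so they have anchors. As $2^d>w$, two leaves have the same anchor. Let $p,p'$ be the sources of the label of their lowest common ancestor. From the moment $p$ is claimed, it is within $d^*$-distance $Z$ of the label of its leaf, and so within $2Z$ of the common anchor. The same holds for $p'$. Hence $d^*(p,p')\le4Z$ just before the link between them was added, a contradiction.
\end{proof}

\begin{corollary}\label{cor:links}
For every node $y$, at most $w^2$ links with both ends in $U_y\cup S_y$ are added before step $y$.
\end{corollary}
\begin{proof}
If two of them had the same pair of anchors, then the ends of the later one would have been at $d^*$-distance at most $4Z+\Lambda+2\le5Z$ before it was added.
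\end{proof}

\begin{corollary}\label{cor:batch}
Every graph $B_x$ has an $h'$-shortcut partition, where $h'=(h\log w)^{O(1)}$.
\end{corollary}
\begin{proof}
Let $S=F_x\cap V_x$. Then $B_x-S$ is a disjoint union of one graph for each child $y$. By Corollary~\ref{cor:links}, this graph is the union of the interiors of at most $2w^2$ bridges and links, and these interiors are shortest paths in $G[F_x\cap U_y]$. A vertex of degree at least $3$ in the union is an end of the intersection of two of these paths, so there are at most $4w^4$ such vertices. Thus Corollary~\ref{cor:base}(a) applies. Every $S$-minor of $B_x$ is a subgraph of the torso of $x$, and so is $h$-good. Now apply Lemma~\ref{lem:elim}.
\end{proof}

For a branch, let $\aset_t$ be the set of times $s<t$ such that some vertex of time $s$ lies in $U_{x_t}\cup S_{x_t}$. Note that $\aset_t\subseteq\aset_{t-1}\cup\{t-1\}$.

\begin{corollary}\label{cor:alive}
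$|\aset_t|\le W$ for every $t$.
\end{corollary}
\begin{proof}
Let $y=x_t$. At most $w$ times occur in $S_y$. Suppose that $s<t$ occurs in $U_y$ but not in $S_y$. All vertices of a tree have the same time, so $U_y$ contains a center of time $s$. This center is not on a bridge of step $x_s$, since such a bridge would have a vertex of time $s$ in $S_y$. So it is an inner vertex of a link of step $x_s$. The inner vertices of that link have time $s$ and hence lie in $U_y$, so its ends lie in $U_y\cup S_y$. By Corollary~\ref{cor:links}, there are at most $w^2$ such times $s$.
\end{proof}

\subsection{Choosing the radii}\label{sec:radii}

Fix a branch. Everything that we define for a time $t$, or for a center of time $t$, is determined by $G$, the nodes $x_0,\dots,x_t$, and the steps $x_0,\dots,x_{t-1}$. So the radii are available when Phase 3 needs them, and they do not depend on how the branch continues. Intervals of times and of priorities are sets of integers.

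\subsubsection*{Priorities.}

We first label the unboundedly many times by boundedly many priorities. The labeling resembles the one used to determinize $\omega$-automata \cite{Pit07}. View $\aset_t$ as an increasing list. Let $\lambda(t)\in[0,W]$ be the length of the longest common prefix of $\aset_{t-1}$ and $\aset_t$, with $\lambda(0)=0$. The \emph{priority} of $t$ is
\[\pr(t)=1+M\,(W-\lambda(t))+\big(|\{t'<t:\lambda(t')=\lambda(t)\}|\bmod M\big)\ \in[1,Q].\]
An interval $(s,t]$ is a \emph{span} if $s\in\aset_t$.

\begin{observation}\label{obs:unique}
If an interval is a union of at most $6(L+1)$ spans, then exactly one of its times has maximum priority.
\end{observation}
\begin{proof}
Consider one span $(s,t]$. For each $t'\in(s,t]$ we have $s\in\aset_{t'}$. Let $k(t')$ be the number of entries of $\aset_{t'}$ smaller than $s$. This number is less than $W$ and never increases. Call $t'$ \emph{special} if $t'=s+1$ or $k(t')<k(t'-1)$. There are at most $W$ special times. If $t'$ is special, the common prefix does not contain $s$, so $\lambda(t')\le k(t')$. Otherwise it contains $s$, so $\lambda(t')>k(t')=k(t'')\ge\lambda(t'')$, where $t''$ is the last special time before $t'$. Thus the minimum of $\lambda$ on the span is attained at most $W$ times.

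On the whole interval, the minimum of $\lambda$ is therefore attained at most $M$ times. These times are consecutive among all times with this value of $\lambda$, so their priorities are distinct. They exceed all other priorities in the interval.
\end{proof}

\subsubsection*{Windows and radii.}

A \emph{record} of a walk is a vertex, other than the first, whose time is smaller than the times of all vertices before it. For a center $z$ of finite time and $0\le i\le L$, let $a_i(z)$ be the smallest time that occurs on a walk from $z$ with length at most $6i$ and at most $i$ records. Then $\tau(z)=a_0(z)\ge a_1(z)\ge\dots\ge a_L(z)$. The \emph{window} of $z$ is $I(z)=[a_L(z),\tau(z)]$. By \eqref{eq:stay}, if a record lowers the minimum time from $t$ to $s$, then $(s,t]$ is a span. So $(a_L(z),\tau(z)]$ is a union of at most $L$ spans.

For a positive integer $k$, let $\nu(k)$ be the exponent of the largest power of $2$ that divides $k$. Define
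\begin{align*}
X_i(z)&=\max\{\pr(t): a_{2N+i}(z)\le t\le a_{2N-i}(z)\} &&(0\le i\le 2N),\\
Y_i(z)&=\max\{\nu(k): X_{N-i}(z)\le k\le X_{N+i}(z)\} &&(0\le i\le N).
\end{align*}
Both sequences are nondecreasing in $i$. Finally, let
\[\varphi(z)=\frac1{N-1}\sum_{i=1}^{N-1}Y_i(z),\qquad b(z)=8\cdot\min_{k\in\mathbb Z}\Big|\varphi(z)-\frac k2\Big|.\]
Then $0\le b(z)\le 2$, as required.

Two centers $z,z'$ with $\tau(z)\le\tau(z')<\infty$ are \emph{close} if they are joined by a walk of length at most $6$ on which every vertex has time equal to $\tau(z)$ or at least $\tau(z')$.

\begin{observation}\label{obs:close}
If $z$ and $z'$ are close (in either order), then
\begin{equation}\label{eq:interlace}
a_{i+1}(z)\le a_i(z'),\qquad X_i(z')\le X_{i+1}(z),\qquad Y_i(z')\le Y_{i+1}(z)
\end{equation}
whenever the indices are in range. Moreover, $|\varphi(z)-\varphi(z')|\le1/32$ and $|b(z)-b(z')|\le1/4$, and in the end $d^*(z,z')\le22Z$.
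\end{observation}
\begin{proof}
The walk between $z$ and $z'$ has at most one record in either direction. Prepending it to a walk from $z'$ gives the first inequality. Using this inequality in both directions, we see that the interval defining $X_i(z')$ is contained in the one defining $X_{i+1}(z)$. This gives the second inequality, which gives the third in the same way. Summing the third over $1\le i\le N-1$ yields
\[\varphi(z')\le\varphi(z)+\frac{Y_N(z)}{N-1}\le\varphi(z)+\frac{\log Q}{N-1}\le\varphi(z)+\frac1{32}.\]
For the last statement, traverse the walk from the later center, split it at its record if there is one, and apply Observation~\ref{obs:closed} to each part.
\end{proof}

A \emph{chain} is a sequence $z_1,\dots,z_m$ of centers with strictly increasing times, in which consecutive centers are close. We divide it into \emph{stages}. Put $j_0=1$, and as long as $j_c\le m$, define
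\[t_c=\tau(z_{j_c}),\qquad j_{c+1}=1+\max\{j\le m: a_L(z_j)\le t_c\}.\]
Then $j_{c+1}>j_c$. The \emph{number of stages} is the index $c$ for which $j_c=m+1$.

\begin{lemma}\label{lem:rise}
If a chain has more than $10$ stages, then there are indices $k<k'$ with $b(z_k)\le1/4$ and $b(z_{k'})\ge7/4$.
\end{lemma}
\begin{proof}
It suffices to find two centers of the chain at which $\varphi$ differs by at least $1$. Indeed, between them $\varphi$ moves in steps of at most $1/32$. It passes a multiple of $1/2$, and afterwards it passes the point $1/4$ further on. The indices at which it first does so are the required $k$ and $k'$.

The times $t_0<\dots<t_{10}$ are defined. If $c\le9$ and $t_c\in I(z_j)$, then $j<j_{c+1}$, so $\tau(z_j)<t_{c+1}$. Thus no window of the chain contains two of these times, and for $1\le c\le c'\le9$,
\begin{equation}\label{eq:window}
\text{a window of the chain that meets $[t_c,t_{c'}]$ is contained in $(t_{c-1},t_{c'+1})$.}
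\end{equation}

\emph{An interval with a unique maximum.}
For $2\le c\le7$, let $j=j_{c+1}-1$. Then $t_c\in I(z_j)$, so $t_{c-1}<a_L(z_j)\le t_c$. Since $z_j$ and $z_{j+1}$ are close, $(\tau(z_j),t_{c+1}]$ is a span. Hence $(a_L(z_j),t_{c+1}]$ is a union of at most $L+1$ spans. The union of these six intervals is an interval $J$ with $(t_2,t_8]\subseteq J\subseteq(t_1,t_8]$. By Observation~\ref{obs:unique}, it has a unique time $s^*$ of maximum priority.

\emph{Two disjoint intervals of priorities.}
Let $t\in[t_0,t_9]$. We have $a_{2N}(z_1)\le t_0$ and $a_{2N}(z_{j_{10}})>t_9$. So by \eqref{eq:interlace}, some $j$ satisfies
\[a_{2N}(z_j)\le t<a_{2N}(z_{j+1})\le a_{2N-1}(z_j).\]
Write $z[t]$ for this center $z_j$. Then $t\in I(z[t])$ and $X_1(z[t])\ge\pr(t)$. Define
\[\Gamma=\big[\min_jX_N(z_j),\ \max_jX_N(z_j)\big],\qquad E(z)=[X_1(z),X_{2N-1}(z)].\]
Every $t\in[t_0,t_9]$ has $\pr(t)\le X_N(z[t])\le\max\Gamma$. It follows that
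\begin{equation}\label{eq:inside}
\text{if $t\in[t_1,t_8]$ and $\pr(t)\ge\min\Gamma$, then $E(z[t])\subseteq\Gamma$,}
\end{equation}
because $X_{2N-1}(z[t])$ is the priority of a time in $I(z[t])$, and $I(z[t])\subseteq(t_0,t_9)$ by \eqref{eq:window}.

Choose $s_1\in I(z_{j_4})\subseteq(t_3,t_4]$ with $\pr(s_1)=X_N(z_{j_4})$, and $s_2\in I(z_{j_7})\subseteq(t_6,t_7]$ with $\pr(s_2)=X_N(z_{j_7})$. Then \eqref{eq:inside} applies to $s_1$ and $s_2$. It also applies to $s^*$, as $\pr(s^*)\ge\pr(s_1)$. By \eqref{eq:window}, the windows $I(z[s_1])\subseteq(t_2,t_5)$ and $I(z[s_2])\subseteq(t_5,t_8)$ are disjoint subsets of $J$. So one of them, say $I(z[s_i])$, misses $s^*$, and then
\[X_{2N-1}(z[s_i])<\pr(s^*)\le X_1(z[s^*]).\]
Therefore $E(z[s_i])$ and $E(z[s^*])$ are disjoint subintervals of $\Gamma$.

\emph{Two values of $\varphi$.}
Let $\mu$ be the maximum of $\nu$ on $\Gamma$. It is attained at a single integer $k^*$, since between two odd multiples of $2^\mu$ there is a multiple of $2^{\mu+1}$. One of the two disjoint intervals, say $E(z)$, misses $k^*$. Then $Y_{N-1}(z)\le\mu-1$, so $\varphi(z)\le\mu-1$. On the other hand, $k^*$ lies between $X_N(z_j)$ and $X_N(z_{j+1})$ for some $j$. By \eqref{eq:interlace}, both of these values lie in $[X_{N-1}(z_j),X_{N+1}(z_j)]$. Hence $Y_1(z_j)\ge\mu$, so $\varphi(z_j)\ge\mu$.
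\end{proof}

\subsection{Completing the proof}

\begin{lemma}\label{lem:near}
If $\dist_G(u,v)\le1$, then $d^*(u,v)=O(LZ)$ at the end of the construction.
\end{lemma}
\begin{proof}
Let $P$ be a shortest $u$-$v$ path, and let $x$ be the first step that claims a vertex of $P$. Then $P$ meets $U_x$ and avoids $S_x$, so it lies in $F_x$. Let $p$ and $p'$ be the first and the last vertex of $P$ claimed in step $x$. By Observation~\ref{obs:closed}, $d^*(p,p')\le11Z$. By symmetry, it remains to show that $d^*(u,p)=O(LZ)$.

We may assume that $u\ne p$, so $u$ is free after step $x$. Consider the branch that ends at the step in which $u$ is claimed. It passes through $x$, and steps off this branch do not affect the routes of $u$.

Let $R_1$ be a shortest route of $u$ at the end of step $x$, and let $z_1$ be its center. For each later step of the branch in which $g(u)\le f(u)$, list the center $z(u)$ and the forest path from $u$ to it. This gives centers $z_2,\dots,z_{m+1}$ and paths $R_2,\dots,R_{m+1}$, where $m\ge1$ and $u$ joins the tree of $z_{m+1}$. The times of $z_1,\dots,z_{m+1}$ strictly increase. Let $\rho_j$ be the length of $R_j$. By Observation~\ref{obs:route}, for $j\le m$ the walk $R_j$ is a shortest route of $u$ from the end of the step in which it is listed until the start of the step of $z_{j+1}$. Following $P$ to $p$ gives a route of length at most $3$ after step $x$, so
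\[3\ge\rho_1\ge\rho_2\ge\dots\ge\rho_{m+1}.\]
Every vertex of $R_j$ has time at least $\tau(z_j)$. For $j\le m$, its time is either $\tau(z_j)$ or at least $\tau(z_{j+1})$. So the walks $R_j$ and $R_{j+1}$ show that $z_j$ and $z_{j+1}$ are close.

We claim that
\begin{equation}\label{eq:squeeze}
\rho_j\le b(z_j)+5/4\quad\text{for }1\le j\le m,\qquad\qquad b(z_j)<\rho_j\quad\text{for }2\le j\le m.
\end{equation}
The second inequality holds because $u$ is not claimed in the step of $z_j$. For the first, consider the end of the step in which $R_j$ is listed. Follow $P$ from $u$ to its first claimed vertex, and then follow the tree of that vertex to its center $z'$. This is a route of length at most $1+b(z')\le3$, so $\rho_j\le1+b(z')$. On this route and on $R_j$, every vertex is still free or has time $\tau(z')$ or $\tau(z_j)$. Hence $z'$ and $z_j$ are close, and $b(z')\le b(z_j)+1/4$. This proves \eqref{eq:squeeze}. For $j=1$ the center $z'$ is that of $p$, so we also get $d^*(p,z_1)\le22Z+2$.

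By \eqref{eq:squeeze}, all $k<k'\le m$ satisfy $b(z_{k'})<\rho_{k'}\le\rho_k\le b(z_k)+5/4$. By Lemma~\ref{lem:rise}, the chain $z_1,\dots,z_m$ has at most $10$ stages.

Consider one stage $c$, and put $j=j_{c+1}-1$. Since $a_L(z_j)\le t_c$, there is a walk from $z_j$, of length at most $6L$ and with at most $L$ records, that ends at its first vertex $q$ of time at most $t_c$. Splitting it at its records and applying Observation~\ref{obs:closed} to each part gives $d^*(z_j,q)\le11ZL$. Now prepend to this walk the walks $R_{j_c}$ (reversed) and $R_j$. We obtain a walk from $z_{j_c}$ to $q$ of length at most $6L+6=\Lambda-4$ whose inner vertices have time at least $t_c$. So $d^*(z_{j_c},q)\le11Z$. Finally, $d^*(z_j,z_{j+1})\le22Z$ by Observation~\ref{obs:close}. Altogether,
\[d^*(z_{j_c},z_{j_{c+1}})\le11Z(L+3).\]
Summing over the stages gives $d^*(z_1,z_{m+1})\le110Z(L+3)$. Since $d^*(u,z_{m+1})\le2$, we conclude that $d^*(u,p)=O(LZ)$.
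\end{proof}

We now take an $h'$-shortcut partition of every graph $B_x$, as given by Corollary~\ref{cor:batch}, and add every tree to the cluster of its center. This partitions $V(G)$ into clusters of diameter at most $h'+4$.

Let $\dist_G(u,v)\le1$. By Lemma~\ref{lem:near}, there is a $u$-$v$ path of $d^*$-length at most $D=O(\log^3w)$. It has at most $D$ unmarked edges, each of length at most $1$. Removing them leaves at most $D+1$ subpaths of marked edges. Each subpath lies in one graph $B_x$ together with its trees, and the centers of its two ends are at distance at most $D$ in $B_x$. By Observation~\ref{obs:basic}(b), we can replace it by a walk of length $O(h'D)$ with $O(h'D)$ crossing edges. So our partition is an $O(h'D^2)$-shortcut partition of $G$, and $h'D^2=(h\log w)^{O(1)}$. This proves Lemma~\ref{lem:sum}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
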